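\documentclass[11pt,reqno,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\renewcommand{\hat}{\widehat}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\negl}{\mathrm{negl}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\title{On asymptotics of the MLE of a completely monotone density\\ and of a Gaussian mixture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find the pointwise limit distribution of the maximum likelihood estimator (MLE) of a completely monotone density $p_0$. If the mixing distribution has a component of full support with heavy enough tails, for instance a log-normal one, and satisfies a weak moment condition, then $\sqrt{n/\log n}\,(\hat p_n(x)-p_0(x))$ is asymptotically centered normal with variance $p_0(x)/(\pi^2x)$. This variance is optimal in the local minimax sense. The result follows from an equivalence between the MLE and a sinc kernel estimator with an explicit bandwidth. The same proof gives the limit distributions of the Kiefer--Wolfowitz estimator of a Gaussian location mixture, and of the associated empirical Bayes rule, for priors with polynomial tails.
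\end{abstract}

\bigskip
Keywords: completely monotone, empirical Bayes, maximum likelihood, mixture, nonparametric estimation, shape constraints

\section{Introduction}

An estimator defined by a shape constraint needs no bandwidth, but it is only given implicitly, and this makes its limit distribution hard to find. For a decreasing density the pointwise limit, at rate $n^{1/3}$, is due to Prakasa Rao \cite{PR}. For a convex density the rate is $n^{2/5}$, and the limit was obtained by Groeneboom, Jongbloed and Wellner \cite{GJW}. The same process governs the log-concave MLE \cite{BRW}. Monotonicity and convexity are the first two members of the scale of multiply monotone constraints. Balabdaoui and Wellner \cite{BW} developed a limit theory for the higher members, conditionally on a conjecture about splines that was later disproved \cite{BFW}.

For a probability mass function the rate is $\sqrt n$, and the limit is a projection of a Gaussian vector. This was shown by Jankowski and Wellner \cite{JW} under monotonicity and by Balabdaoui, Durot and Koladjo \cite{BDK} under convexity. The latter paper is our starting point. It derives the limit of the least squares estimator from the Fenchel conditions of a mixture problem, and asks when that limit depends only on the behavior of the truth near the point considered. The discrete theory has since reached the end of the scale, namely complete monotonicity \cite{BdF}; see also \cite{LT} for Poisson mixtures.

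\medskip
For densities, the end of the scale has remained out of reach. By Bernstein's theorem, a density on $(0,\infty)$ is completely monotone exactly when it is a mixture of exponentials,
\begin{equation}\label{eq:cm}
p_0(x)=\int_0^\infty\lambda e^{-\lambda x}\,d\Pi_0(\lambda).
\end{equation}
Jewell \cite{Jewell} proved in 1982 that the MLE $\hat p_n$ exists and is unique and consistent. Its limit distribution was one of the motivations for the work on multiply monotone densities, and is recorded as unknown in \cite{BFW}. It is pointed out in \cite[Section 1.1]{BW} that no pointwise limit theory is available for the MLE in any class of mixed densities with a smooth kernel.

The other classical example of such a class is the Gaussian location mixture \cite{KW}. There, Hellinger rates that are parametric up to logarithms go back to \cite{GvdV,Zhang}, and sharp versions are the subject of \cite{HM,WL}. Bounds on the number of atoms are given in \cite{PW}, adaptation to finite mixtures is studied in \cite{ZV}, and local error bounds up to logarithms are obtained in \cite{local}. To our knowledge, the pointwise limit distribution has not been found in either model for any mixing distribution with a continuous component.

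\medskip
We solve this problem in both models for mixing distributions that have a heavy-tailed component of full support. In model \eqref{eq:cm} we prove that
\[
\sqrt{\frac n{\log n}}\,\big(\hat p_n(x)-p_0(x)\big)\to_d\mathcal N\Big(0,\frac{p_0(x)}{\pi^2x}\Big),\qquad x>0 .
\]
In contrast to the monotone and convex cases, the limit is Gaussian and involves no derivative of $p_0$, so it yields a confidence interval with nothing to tune. For Gaussian mixtures the rate is $\sqrt n(\log n)^{-1/4}$. Both results, and their analogues for all derivatives, come from one statement. Once the model is written as a location mixture, the MLE is asymptotically equivalent to the Fourier inversion estimator truncated at the frequency where the characteristic function of the kernel has modulus $n^{-1/2}$. Estimators of that type were studied by Davis \cite{Davis}, and with suitable tuning they are efficient over classes of analytic densities \cite{IK,GL}. We show that the MLE, which is not tuned, attains the local minimax bound in the mixture model with the exact constant. Light-tailed mixing distributions are not covered; see Section \ref{sec:practical}.

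\medskip
Low frequencies are handled by integrating the Fenchel conditions against a test function, a device familiar from the theory of smooth functionals \cite{LT,vdG}. High frequencies are absent from every mixture. The difficulty lies in the band between them, where the MLE is nonlinear and where a bound that loses a power of $\log n$ is of no use. We control this band by a localized energy inequality, in the manner of Caccioppoli's inequality for elliptic equations, combined with the Szeg\H{o} (Wiener--Hopf) factorization of the true density.

\medskip
Section \ref{sec:notation} fixes the notation. Section \ref{sec:char} contains the characterization of the MLE, our assumption and a preliminary rate. The limit theorems and the minimax bound are stated in Section \ref{sec:asymp}, and their use and scope are discussed in Section \ref{sec:practical}. The proofs occupy Section \ref{sec:proofs}.

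\section{Notation}\label{sec:notation}

\begin{itemize}
\item For a probability measure $G$ on $\RR$ we put $f_G=k*G$, where the kernel $k$ is one of
\[
\text{(E)}\quad k(s)=\exp(s-e^s),\qquad\qquad\text{(G)}\quad k(s)=(2\pi)^{-1/2}e^{-s^2/2}.
\]
Both kernels are entire, bounded on the strip $|\Im s|\le1$, and less than $1$ on $\RR$.

\item The observations $Z_1,\dots,Z_n$ are i.i.d.\ with law $P_0$ and density $f_0=f_{G_0}$. Their empirical measure is $\PP_n$. The MLE $\hat G_n$ maximizes $\sum_i\log f_G(Z_i)$ over all probability measures $G$ on $\RR$, and $\hat f_n=f_{\hat G_n}$. We write
\[
\nu=\PP_n-P_0,\qquad m=\hat G_n-G_0,\qquad u=\hat f_n-f_0=k*m .
\]

\item Model (E) is \eqref{eq:cm} on the logarithmic scale. If $X_i$ has density $p_0$, then $Z_i=\log X_i$ has density $f_0$, with $G_0$ the law of $-\log\lambda$ under $\Pi_0$. Thus $p_0(x)=f_0(\log x)/x$ and $\hat p_n(x)=\hat f_n(\log x)/x$.

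\item A function $\varphi$ is identified with the measure $\varphi(s)\,ds$. The Fourier transform is $\F\mu(\omega)=\int e^{-i\omega s}d\mu(s)$, and $\check\beta$ is the inverse transform of $\beta$. We set $K=\F k$. In (E), $K(\omega)=\Gamma(1-i\omega)$ and $|K(\omega)|^2=\pi\omega/\sinh(\pi\omega)$. In (G), $K(\omega)=e^{-\omega^2/2}$.

\item We put $L=\log n$ and define $\Omega=\Omega_n>0$ by
\[
|K(\Omega)|=n^{-1/2}.
\]
Hence $\Omega\sim L/\pi$ in (E) and $\Omega=\sqrt L$ in (G). The sinc kernel estimator is
\[
\widetilde f_n=D_n*\PP_n,\qquad D_n(s)=\frac{\sin(\Omega s)}{\pi s},\qquad \F D_n=\mathbf 1_{[-\Omega,\Omega]}.
\]

\item The letters $C,c$ denote positive constants that do not depend on $n$ and may change from line to line. The relation $x\lesssim y$ means that $x\le L^Cy$, so it \emph{ignores powers of $\log n$}. All inequalities are meant for large $n$.
\end{itemize}

\section{Characterization and preliminary rate of the MLE}\label{sec:char}

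The MLE exists in both models and satisfies the following Fenchel conditions \cite{Jewell,Lindsay}.

\begin{prop}\label{prop:char}
Let $d\rho=ds-d\PP_n/\hat f_n$ and
\[
V(t)=\int k(s-t)\,d\rho(s)=1-\frac1n\sum_{i=1}^n\frac{k(Z_i-t)}{\hat f_n(Z_i)} .
\]
Then $0\le V\le1$ on $\RR$, and $V=0$ on the support of $\hat G_n$.
\end{prop}

Since $V\ge0$, we have $\int k(s-t)\,d|\rho|(s)\le2$ for all $t$. Consequently, for every finite complex measure $\mu$,
\begin{equation}\label{eq:dual}
\int(k*\mu)\,d\rho=\int V\,d\mu,\qquad\sup_t|\rho|([t,t+1])\le C,\qquad\hat f_n\,\rho=u-\nu .
\end{equation}
In particular, for every bounded measurable $\alpha\ge0$,
\begin{equation}\label{eq:energy}
\int k*(\alpha m)\,d\rho=-\int\alpha V\,dG_0\le0 .
\end{equation}

\medskip\noindent\textbf{Assumption (A).} There are $c_0,C_0>0$, $q\ge1$ and $\gamma\in(0,1)$ such that $dG_0(t)\ge g(t)\,dt$ as measures, and
\begin{align*}
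&\text{in model (E):}&&g(t)=c_0\exp(-|t|^q),&&\textstyle\int e^{\gamma|t|}\,dG_0(t)\le C_0;\\
&\text{in model (G):}&&g(t)=c_0(1+|t|)^{-q},&&\textstyle\int|t|^\gamma\,dG_0(t)\le C_0 .
\end{align*}

In (E) this holds when $\Pi_0$ is log-normal, beta prime, log-logistic or half-Cauchy. In (G) it holds for Student, Cauchy and horseshoe priors. No smoothness is required and atoms are allowed. Indeed, if $G_1$ satisfies (A) and $G_2$ satisfies only the moment condition, then $\epsilon G_1+(1-\epsilon)G_2$ satisfies (A) for every $\epsilon\in(0,1]$. The assumption therefore holds on a set that is dense in total variation. It implies
\begin{equation}\label{eq:tails}
f_0(s)\ge c\,g(|s|+1),\qquad
P_0(|Z|>M)\le\begin{cases}Ce^{-\gamma M}&\text{in (E)},\\ CM^{-\gamma}&\text{in (G)}.\end{cases}
\end{equation}

\begin{prop}\label{prop:rate}
Under (A), with probability tending to one,
\begin{equation}\label{eq:rate}
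\sup_{|s|\le L^3}\big(|u(s)|+|u'(s)|\big)\lesssim n^{-1/2},\qquad\int_{|t|\le L^3}V\,dG_0\lesssim n^{-1}.
\end{equation}
In model (E) we also have $\Delta^2:=\int u^2/(\hat f_n+f_0)\lesssim n^{-1}$ with probability tending to one.
\end{prop}

Error bounds up to logarithms are of a known type \cite{GvdV,Zhang,local}. We include a proof because we need the bound on $V$ as well.

\section{Asymptotics of the MLE}\label{sec:asymp}

\subsection{The limit distribution}

The main result says that the MLE is asymptotically a linear estimator.

\begin{theorem}\label{thm:main}
Assume (A) in model (E) or (G). For every integer $j\ge0$, every $\varepsilon>0$ and every compact interval $I$,
\[
\sup_{s\in I}\big|\hat f_n^{(j)}(s)-\widetilde f_n^{(j)}(s)\big|=O_p\big(n^{-1/2}\,\Omega_n^{\,j}\,(\log n)^\varepsilon\big).
\]
This remains true if $G_0$ depends on $n$, provided that the constants in (A) do not.
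\end{theorem}

The standard deviation of $\widetilde f_n^{(j)}(s)$ has order $n^{-1/2}\Omega_n^{j+1/2}$, which dominates this remainder. We obtain the following two limit theorems.

\begin{theorem}\label{thm:cm}
Let $p_0$ be given by \eqref{eq:cm}. Assume that for some $c_0,\gamma>0$ and $q\ge1$,
\[
d\Pi_0(\lambda)\ge c_0\exp(-|\log\lambda|^q)\,\frac{d\lambda}\lambda,\qquad\int(\lambda^\gamma+\lambda^{-\gamma})\,d\Pi_0(\lambda)<\infty .
\]
Then the MLE $\hat p_n$ over all completely monotone densities satisfies, for every $x>0$ and every integer $j\ge0$,
\[
\sqrt{\frac n{(\log n)^{2j+1}}}\,\big(\hat p_n^{(j)}(x)-p_0^{(j)}(x)\big)\to_d\mathcal N\Big(0,\frac{p_0(x)}{(2j+1)\,\pi\,(\pi x)^{2j+1}}\Big).
\]
The convergence holds jointly at finitely many distinct points, with independent limits.
\end{theorem}

In model (G), Tweedie's formula gives the posterior mean of the location as $\mathsf t_0(s)=s+f_0'(s)/f_0(s)$. The nonparametric empirical Bayes rule is $\hat{\mathsf t}_n(s)=s+\hat f_n'(s)/\hat f_n(s)$; see \cite{JZ}.

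\begin{theorem}\label{thm:gauss}
Assume (A) in model (G). For every $s\in\RR$ and every integer $j\ge0$,
\begin{align*}
\frac{\sqrt n}{(\log n)^{(2j+1)/4}}\big(\hat f_n^{(j)}(s)-f_0^{(j)}(s)\big)&\to_d\mathcal N\Big(0,\frac{f_0(s)}{(2j+1)\pi}\Big),\\
\frac{\sqrt n}{(\log n)^{3/4}}\big(\hat{\mathsf t}_n(s)-\mathsf t_0(s)\big)&\to_d\mathcal N\Big(0,\frac1{3\pi f_0(s)}\Big).
\end{align*}
Each convergence holds jointly at finitely many distinct points, with independent limits.
\end{theorem}

Every atom of $\hat G_n$ affects the estimator at every point. Nevertheless these limits are localized in the sense of \cite{BDK}: they depend on the truth only through the value of the density at the point considered.

\subsection{Efficiency}

The variances above cannot be improved. Fix $G_0$ and $s$. For $0<\eta<1$, let $\mathcal G_\eta$ be the set of probability measures $G\ll G_0$ with $|dG/dG_0-1|\le\eta$. Let $l\ge0$ be a bounded, continuous, even function that is nondecreasing on $[0,\infty)$. The local maximal risk of an estimator $T_n$ is
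\[
R_n(T_n,\eta)=\sup_{G\in\mathcal G_\eta}\EE_G\,l\Big(\sqrt{n/\Omega_n}\,\big(T_n-f_G(s)\big)\Big).
\]

\begin{theorem}\label{thm:eff}
Assume (A) in model (E) or (G), and let $R=\int l\,d\mathcal N(0,f_0(s)/\pi)$. Then
\[
\liminf_{n\to\infty}\inf_{T_n}R_n(T_n,\eta)\ge R\quad\text{for every }\eta,\qquad\lim_{\eta\downarrow0}\limsup_{n\to\infty}R_n(\hat f_n(s),\eta)=R .
\]
\end{theorem}

Since $p_0(x)=f_0(\log x)/x$, the same optimality holds for $\hat p_n(x)$.

\section{Practical aspects}\label{sec:practical}

Let $z$ be the standard normal quantile of order $1-a/2$. By Theorems \ref{thm:cm} and \ref{thm:gauss}, the intervals
\[
\hat p_n(x)\pm\frac z\pi\sqrt{\frac{\hat p_n(x)\log n}{nx}},\qquad\qquad
\hat{\mathsf t}_n(s)\pm z\sqrt{\frac{(\log n)^{3/2}}{3\pi n\hat f_n(s)}}
\]
cover $p_0(x)$ and $\mathsf t_0(s)$, respectively, with probability tending to $1-a$. They are computed from the MLE alone.

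Two limitations should be kept in mind. First, the remainder in Theorem \ref{thm:main} is smaller than the standard deviation only by a power of $\log n$. Convergence may therefore be slow, and we have not examined coverage in finite samples. Second, the lower bound on $G_0$ in (A) is essential to our proof. Compactly supported mixing distributions, gamma mixing in \eqref{eq:cm} and normal priors in (G) are not covered, and we do not claim that the same constants or logarithmic factors apply to them.

\section{Proofs}\label{sec:proofs}

Until the end of Section \ref{sec:mainproof}, constants depend on $G_0$ only through $c_0,C_0,q,\gamma$. This gives the last sentence of Theorem \ref{thm:main}.

\subsection{Two lemmas on mixtures}

\begin{lemma}\label{lem:local}
Let $\varphi=k*\mu$ with $|\mu|(\RR)\le2$, and put $e_\varphi(s)=\|\varphi\|_{L_2[s-1/2,s+1/2]}+n^{-9}$. For real $s$ and complex $|z|\le1/L$,
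\[
|\varphi(s+z)|\le CL\,e_\varphi(s),\qquad|\varphi'(s+z)|\le CL^2e_\varphi(s).
\]
\end{lemma}

\begin{proof}
The function $\varphi$ is bounded by $C$ on the strip $|\Im s|\le1$, so its Taylor coefficients at $s$ are bounded by $C$. Its Taylor polynomial of degree $\lceil15L\rceil$ therefore approximates it within $Cn^{-10}$ for $|z|\le1/2$. Expand this polynomial in the orthonormal Legendre basis of $[-1/2,1/2]$. The $j$th basis element is at most $\sqrt{2j+1}(1+C|z|)^j$ in modulus. The Cauchy--Schwarz inequality gives the first bound for $|z|\le2/L$, and Cauchy's estimate gives the second.
\end{proof}

\begin{lemma}\label{lem:harnack}
If $B\ge1$ and $f_0(s)\ge e^{-B}$, then $|f_0(s+z)/f_0(s)-1|\le1/2$ for complex $|z|\le c/B$.
\end{lemma}

\begin{proof}
For real $x$ and $|z|\le1/4$, both kernels satisfy
\[
|k(x+z)|\le Ck(x)^{1/2},\qquad|\log k(x+z)-\log k(x)|\le C|z|\big(1+|\log k(x)|\big).
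\]
Split $\int|k(s+z-t)-k(s-t)|\,dG_0(t)$ according to whether $k(s-t)<e^{-2B-C_1}$ or not. For large $C_1$, the first inequality bounds the first part by $e^{-B}/4$. For small $c$, the second inequality bounds the other part by $f_0(s)/4$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:rate}}

\emph{A global bound.} We use the basic inequality for convex models, as in \cite{vdG}. Let $\phi_G=(f_G-f_0)/(f_G+f_0)$ and $\phi=\phi_{\hat G_n}$. Then $f_0/\hat f_n=(1-\phi)/(1+\phi)\ge1-2\phi$. Also $P_0\phi=-\Delta^2/2$ and $P_0\phi^2\le\Delta^2$. As $\int V\,dG_0=1-\PP_n(f_0/\hat f_n)$, we get
\begin{equation}\label{eq:basic}
\int V\,dG_0+\Delta^2\le2\nu(\phi).
\end{equation}
Let $1\le M\le n$ and $\mathcal A=\{s:|s|\le M,\ f_0(s)\ge n^{-3}\}$. By Markov's inequality, $|\nu|(\mathcal A^c)\le LP_0(\mathcal A^c)$ with probability tending to one.

Round the coefficients of the Taylor polynomials in the proof of Lemma \ref{lem:local} on each unit interval. This shows that $\{f_G\}$ has an $n^{-5}$-net for the supremum norm on $[-M,M]$ with logarithmic cardinality at most $CML^2$. It induces a $2n^{-2}$-net of $\{\phi_G\mathbf 1_{\mathcal A}\}$. Since $|\phi_G|\le1$, Bernstein's inequality and a union bound give, with probability tending to one,
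\[
|\nu(\phi_G\mathbf 1_{\mathcal A})|\le C\big(P_0\phi_G^2\cdot ML^2/n\big)^{1/2}+CML^2/n\qquad\text{for all }G.
\]
Inserting these bounds in \eqref{eq:basic} yields
\[
\int V\,dG_0+\Delta^2\lesssim M/n+P_0(|Z|>M).
\]
Note that $\|u\|_1^2$ and $\|u\|_2^2$ are at most $2\Delta^2$. In (E), the choice $M=L^2$ and Lemma \ref{lem:local} finish the proof. In (G), the choice $M=\sqrt n$ gives $\|u\|_\infty\lesssim n^{-\gamma/4}$, which we now improve locally.

\medskip
\emph{Localization in model (G).} Let $T=L^8$, $\alpha(t)=e^{-t^2/(2T^2)}$, $\widetilde\alpha=k*\alpha$ and $u_\alpha=k*(\alpha m)$. With $\tau^2=1/(T^2+1)$ and $Y$ standard normal,
\begin{equation}\label{eq:mehler}
u_\alpha(s)=\widetilde\alpha(s)\,\EE_Y\,u(s-\tau^2s+i\tau Y).
\end{equation}
By linearity it suffices to check this when $m$ is a point mass. It then follows by completing the square, because $\EE\,k(\cdot+i\tau Y)$ is the $\mathcal N(0,1-\tau^2)$ density. The same computation gives $|u_\alpha|\le C\widetilde\alpha$.

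Let $\mathcal J=[-TL,TL]$. For $s\in\mathcal J$ and $|Y|\le L$, the argument of $u$ in \eqref{eq:mehler} lies within $2L/T$ of $s$. The event $|Y|>L$ contributes $O(n^{-10})$ to the expectation and to its derivative. Lemma \ref{lem:local} thus gives, on $\mathcal J$,
\begin{equation}\label{eq:ualpha}
|u_\alpha-\widetilde\alpha u|\le CL^{-5}\,\widetilde\alpha\,e_u,\qquad|u_\alpha|+|u_\alpha'|\lesssim\widetilde\alpha\,e_u .
\end{equation}
Within distance one of $\mathcal J$ we have $1/f_0\lesssim1$, so $\hat f_n/f_0\to1$ uniformly there. Jensen's inequality for the posterior gives $(f_0'/f_0)^2\le2\log(1/f_0)$, as in \cite{JZ}. Hence $f_0$ varies by a factor of at most $L$ over unit distances in this range. With $\mathcal E=\int_{\mathcal J}\widetilde\alpha u^2/f_0$, it follows that
\[
\int_{\mathcal J}\widetilde\alpha\,e_u^2/f_0\le CL\,\mathcal E+n^{-9}.
\]
By \eqref{eq:dual} and \eqref{eq:energy},
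\[
\int\alpha V\,dG_0+\int_{\mathcal J}\frac{u_\alpha u}{\hat f_n}=\int_{\mathcal J}\frac{u_\alpha}{\hat f_n}\,d\nu+O(n^{-9}).
\]
By \eqref{eq:ualpha}, the second term on the left is at least $\mathcal E/3-n^{-9}$. With probability tending to one,
\begin{equation}\label{eq:dkw}
\sup_s|\nu((-\infty,s])|\le Ln^{-1/2}.
\end{equation}
Integration by parts and \eqref{eq:ualpha} then show that the right side is $\lesssim n^{-1/2}(\mathcal E^{1/2}+n^{-4})$. Therefore $\mathcal E+\int\alpha V\,dG_0\lesssim n^{-1}$, and Lemma \ref{lem:local} gives \eqref{eq:rate}. \hfill$\Box$

\subsection{Scales, test functions and a factorization}

Fix $0<\delta\le\min(\varepsilon,1)/(100q)$ and put
\[
N=L^\delta,\quad B=N^{3q},\quad b=L/\Omega,\qquad\ell=bN,\quad S=bN^2,\qquad w=B^6/b,\quad W=B^7 .
\]
Here $b\to\pi$ in (E) and $b=\Omega$ in (G). The lengths $\ell\ll S$ are used to localize in space, and the widths $w\ll W$ to localize in frequency. We have $Sw\le W\le L^\varepsilon$ and $W=o(\Omega)$.

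A quantity is \emph{moderate} if it is $O(e^{CB^2})$ for some $C$. It is \emph{negligible}, written $\negl$, if it is $O(e^{-cB^3})$ for some $c>0$. For functions these words refer to the supremum over the stated set. Powers of $L$ are moderate, moderate quantities are at most $n^{o(1)}$, and negative powers of $n$ are negligible. The product of a moderate and a negligible quantity is negligible.

We use two properties of $K$, which follow from the explicit formulas and from Stirling's formula for $\Gamma'/\Gamma$.
\begin{description}
\item[(K1)] $|K|$ is even and decreasing on $[0,\infty)$. The derivative of $\log|K|$ is $O(b)$ on $[-3\Omega,3\Omega]$ and at most $-cb$ on $[\Omega/2,\infty)$.
\item[(K2)] On the complex disc $|\omega-\Omega|\le3\Omega/4$, $K$ is analytic and has no zero, and $|K'/K|\le\ell_0:=Cb\log L$.
\end{description}
By (K1), $1/(\sqrt n|K|)$ is negligible on $|\omega|\le\Omega-w/2$. Likewise $\sqrt n|K|$ is negligible on $|\omega|\ge\Omega+w/2$, and so is its integral over that set against any fixed power of $|\omega|$.

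Fix an even function $\theta_0:\RR\to[0,1]$ that equals $1$ on $[-1,1]$, vanishes outside $[-2,2]$ and satisfies the Gevrey bounds $|\theta_0^{(j)}|\le C^{j+1}j!^2$. Put $\theta(s)=\theta_0(s/S)$. Such bounds are preserved under multiplication by a function that is analytic and bounded near the support. Optimizing over $j$ gives the standard implications
\begin{equation}\label{eq:gevrey}
\begin{aligned}
\|\varphi^{(j)}\|_1\le AR^jj!^2\ \text{ for all }j&\ \Longrightarrow\ |\F\varphi(\eta)|\le CAe^{-c\sqrt{|\eta|/R}},\\
\|\varphi^{(j)}\|_2\le AR^jj!^2\ \text{ for all }j&\ \Longrightarrow\ \textstyle\int e^{c\sqrt{|\eta|/R}}|\F\varphi(\eta)|^2d\eta\le CA^2 .
\end{aligned}
\end{equation}

Let $\Theta(s)=\exp(1-\cosh(s/S))$ in (E) and $\Theta(s)=\exp(-s^2/(2S^2))$ in (G).

\begin{lemma}\label{lem:deconv}
For $|\omega|\le2\Omega$ there is a function $\psi_\omega$ with $(k*\psi_\omega)(s)=\Theta(s)e^{i\omega s}$ and $|\psi_\omega|\le\Psi/|K(\omega)|$. Here $\Psi$ does not depend on $\omega$, the ratio $\Psi/g$ is moderate on $\RR$, and $\int_{|t|>L^3}\Psi\le n^{-9}$. In (G) one can take $\Psi=C\Theta$.
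\end{lemma}

\begin{proof}
Write $\varphi(s)=\Theta(s)e^{i\omega s}$. In (G), $\F\varphi/K$ is a Gaussian function. Its inverse transform has modulus
\[
\frac S{\sqrt{S^2-1}}\exp\Big(\frac{S^2\omega^2-t^2}{2(S^2-1)}\Big)\le Ce^{\omega^2/2}\Theta(t),
\]
since $|\omega|\le S$.

In (E), let $\mathcal H$ be the polygonal contour from $-\infty-4i\Omega$ through $1-4i\Omega$ and $1+4i\Omega$ to $-\infty+4i\Omega$. Put
\[
\psi_\omega(t)=\frac1{2\pi i}\int_{\mathcal H}e^z\,\varphi(t+\log z)\,\frac{dz}z .
\]
The transform of $\varphi(\cdot+\log z)$ is $z^{i\xi}\F\varphi(\xi)$, so Hankel's formula for $1/\Gamma$ gives $\F\psi_\omega=\F\varphi/K$. On $\mathcal H$ we have $|z|\ge1$ and $|\arg z|\le\pi/2+|\Re z|/(4\Omega)$. Hence
\[
|e^zz^{i\omega}|\le Ce^{\pi|\omega|/2-|\Re z|/2},\qquad|\Theta(t+\log z)|\le C\exp\big(-\tfrac14e^{(|t|-\log|z|)/S}\big).
\]
If $|z|\le e^{|t|/2}$, the last bound is at most $C\exp(-\frac14e^{|t|/(2S)})$. Otherwise $e^{-|\Re z|/4}$ obeys this bound, because $|z|^{1/S}\le|\Re z|+3$ on $\mathcal H$. As $e^{\pi|\omega|/2}\le C\sqrt\Omega/|K(\omega)|$, we may take $\Psi(t)=C\Omega^2\exp(-\frac14e^{|t|/(2S)})$. Then $\log(\Psi/g)\le(CS\log S)^q\le B$. The remaining claims are immediate.
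\end{proof}

The next lemma provides a complex square root of $f_0$ whose spectrum is one-sided.

\begin{lemma}\label{lem:factor}
There is a deterministic function $h:\RR\to\mathbb C$ with the following properties.
\begin{enumerate}
\item[(i)] $|h|^2=f_0$ on $[-2S,2S]$, and $|h|=1$ outside $[-4S,4S]$. Everywhere, $\max(f_0,e^{-B})\le|h|^2\le1$ and $|(\log|h|)'|\le CB$.
\item[(ii)] $h^{\pm1}(s)=\int_{[0,\infty)}e^{i\eta s}\,d\mu_\pm(\eta)$ for complex measures $\mu_\pm$ such that $\int(1+\eta)\,d|\mu_\pm|$ is moderate and $\int_{\eta>W/2}(1+\eta)\,d|\mu_\pm|$ is negligible.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:tails}, $e^{-B}\le f_0\le1$ on $[-4S,4S]$. Let $\Lambda(s)=\theta(s/2)\log f_0(s)$. Lemma \ref{lem:harnack} and Cauchy's estimate give $|\Lambda'|\le CB$ and $|\Lambda^{(j)}|\le B(CB)^jj!^2$. With $H$ the Hilbert transform, put $\Lambda_+=(\Lambda+iH\Lambda)/2$, so that $\F\Lambda_+=\mathbf 1_{(0,\infty)}\F\Lambda$. Let $h=\exp\Lambda_+$. Then $|h|^2=e^\Lambda$, which proves (i).

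For $p\in\{2,\infty\}$ and a large constant $C_1$, set
\[
\|\varphi\|_{(p)}=\sum_{j\ge0}\frac{\|\varphi^{(j)}\|_p}{(C_1B)^jj!^2}.
\]
Leibniz' rule gives $\|\varphi_1\varphi_2\|_{(p)}\le\|\varphi_1\|_{(p)}\|\varphi_2\|_{(\infty)}$. If $\varphi$ is supported in $[-4S,4S]$, then $\|H\varphi\|_\infty\le C(\|\varphi'\|_\infty+\|\varphi\|_\infty\log S)$. Hence $\|\Lambda_+\|_{(\infty)}\le CB^2$, while $\|\Lambda_+\|_{(2)}\le CB\sqrt S$. By the exponential series,
\[
\|h^{\pm1}-1\|_{(2)}\le\|\Lambda_+\|_{(2)}\exp\|\Lambda_+\|_{(\infty)},
\]
which is moderate, and the transform of $h^{\pm1}-1$ is supported in $[0,\infty)$. Now (ii) follows from \eqref{eq:gevrey} and the Cauchy--Schwarz inequality, since $\sqrt{W/B}=B^3$.
\end{proof}

We shall apply \eqref{eq:energy} with the weight $\chi(t)=\exp(-\cosh(t/\ell))$. Shifting the line of integration by $\pm i\ell$ shows that
\begin{equation}\label{eq:chi}
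|\F\chi(\eta)|\le C\ell e^{-\ell|\eta|}.
\end{equation}
The last lemma says that, at frequencies near $\Omega$, multiplying a mixing measure by $\chi$ is nearly the same as multiplying the mixture by $\chi$.

\begin{lemma}\label{lem:symbol}
Fix $A>0$, let $\chi_*=\chi+L^{-A}$, and define
\[
a(s,\omega)=\frac1{2\pi}\int_{-w}^w\F\chi(\eta)\,\frac{K(\omega+\eta)}{K(\omega)}\,e^{i\eta s}\,d\eta .
\]
Then $|\chi_*'|\le\chi_*$. The function $a(s,\cdot)$ is analytic on the disc $|\omega-\Omega|\le\Omega/2$. On this disc, $|a(s,\omega)-\chi(s)|\le\epsilon_n\chi_*(s)$ for all $s\in\RR$, where $\epsilon_n\to0$.
\end{lemma}

\begin{proof}
For each fixed $j\ge1$,
\begin{equation}\label{eq:chider}
|\chi^{(j)}|\le C\ell^{-j}\chi|\log\chi|^j\le C(\ell^{-1}\log L)^j\chi_* .
\end{equation}
This gives the first claim, and (K2) gives the second. Let $M(\eta)=K(\omega+\eta)/K(\omega)$. By (K2), $|M(\eta)|\le e^{\ell_0|\eta|}$ for complex $|\eta|\le2w$. Cauchy's estimate on discs of radius $1/\ell_0$ yields $|M^{(j)}(\eta)|\le e\,j!\,\ell_0^je^{\ell_0|\eta|}$ on $[-w,w]$. Expanding $M$ to a fixed order $J$ and using \eqref{eq:chi}, we obtain
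\[
a(s,\omega)=\sum_{j<J}\frac{M^{(j)}(0)}{j!}(-i)^j\chi^{(j)}(s)+O\big((\ell_0/\ell)^J\big).
\]
Here $M(0)=1$ and $\ell_0/\ell=C(\log L)/N$. Choose $J$ so that the remainder is at most $L^{-A}/N$. By \eqref{eq:chider}, the last claim holds with $\epsilon_n=C(\log L)^2/N$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:mainproof}

We work on the event where Proposition \ref{prop:rate} and \eqref{eq:dkw} hold. Integration by parts gives, for every interval $\mathcal J\subset[-L^3,L^3]$ and every smooth $\varphi$,
\begin{equation}\label{eq:parts}
\Big|\sqrt n\int_{\mathcal J}\varphi\,d(u-\nu)\Big|\lesssim\sup_{\mathcal J}(|\varphi|+|\varphi'|).
\end{equation}
We call a finite measure $\mu$ \emph{tame} if $\F\mu(\omega)/(1+|\omega|)$ is moderate on $\RR$. By Lemma \ref{lem:factor}(ii), multiplication by $h^{\pm1}$ or $\bar h^{\pm1}$ preserves tameness.

\medskip\noindent\textbf{Step 1. The error has no high frequencies.}
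In (E) put $\widetilde m=m$. In (G) put $\widetilde m=\vartheta m$, where $\vartheta=\mathbf 1_{[-L^2,L^2]}*\Theta/\int\Theta$ takes values in $[0,1]$. Define
\[
y=\sqrt n\;k*\widetilde m .
\]
In (G) we have $1-\vartheta\le n^{-10}$ on $[-L^2/2,L^2/2]$. In both models, therefore, $y-\sqrt n\,u$ and each of its derivatives are $O(n^{-9})$ on $[-4S,4S]$. We claim that
\begin{equation}\label{eq:y}
|\F y|\le2\sqrt n|K|\qquad\text{and}\qquad|\F y|\lesssim1\quad\text{on }\RR .
\end{equation}
The first bound is clear. In (E) the second follows from $\|u\|_1\lesssim n^{-1/2}$. In (G) only $|\omega|\le2\Omega$ needs attention. For $|t_0|\le L^2$, the symmetry of $k$, Lemma \ref{lem:deconv} and \eqref{eq:rate} give
\[
\Big|\int\Theta(t-t_0)e^{-i\omega(t-t_0)}dm(t)\Big|=\Big|\int\psi_{-\omega}(s-t_0)u(s)\,ds\Big|\lesssim\frac{n^{-1/2}}{|K(\omega)|}.
\]
Integrating over $t_0$ gives the same bound for $|\F\widetilde m(\omega)|$, which proves \eqref{eq:y}.

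\medskip\noindent\textbf{Step 2. The residual has no low frequencies.}
Define $r=\sqrt n\,\theta\rho$. We claim that
\begin{equation}\label{eq:r}
r\text{ is tame, and }\F r\text{ is negligible on }|\omega|\le\Omega-w .
\end{equation}
On the interval where $\Theta\ge n^{-10}$, the function $1/f_0$ is moderate by \eqref{eq:tails}, and then so is $1/\hat f_n$ by \eqref{eq:rate}. The complement of this interval contributes $O(n^{-9})$ to $\int\Theta\,d|\rho|$. Thus $\sqrt n\,\Theta\rho$ is tame by \eqref{eq:dual} and \eqref{eq:parts}. For $|\omega|\le\Omega-w/2$, Lemma \ref{lem:deconv} and the inequalities $0\le V\le1$ and $g\,dt\le dG_0$ give
\[
\sqrt n\,|\F(\Theta\rho)(\omega)|=\sqrt n\,\Big|\int\psi_{-\omega}V\,dt\Big|\le\frac{\sqrt n}{|K(\omega)|}\Big(\sup\frac\Psi g\int_{|t|\le L^3}V\,dG_0+n^{-9}\Big).
\]
This is negligible by \eqref{eq:rate} and (K1). Finally, $\theta/\Theta$ is a fixed compactly supported Gevrey function of $s/S$, so $|\F(\theta/\Theta)(\eta)|\le CSe^{-c\sqrt{S|\eta|}}$. Since $\sqrt{Sw}\ge B^3$, convolution gives \eqref{eq:r}.

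The error and the residual are linked through $f_0\rho=(u-\nu)(1-u/\hat f_n)$. By \eqref{eq:rate} and \eqref{eq:parts}, this gives
\begin{equation}\label{eq:link}
f_0r=\theta(y-\sqrt n\,\nu)+\mathsf e,\qquad|\F\mathsf e(\omega)|\le n^{-1/3}(1+|\omega|).
\end{equation}

\medskip\noindent\textbf{Step 3. A localized energy inequality.}
Let $y_\chi=\sqrt n\,k*(\chi\widetilde m)$. By \eqref{eq:energy}, $\int y_\chi\,d\rho\le0$. We show that
\begin{equation}\label{eq:locen}
\int y_\chi\,dr\le o_p(1).
\end{equation}
It suffices to bound $\sqrt n\int(1-\theta)y_\chi\,d\rho$. For $s\ge S$, and in (G) also for $s\le-S$, we have $|y_\chi(s)|\le2\sqrt n\,\{\chi(s/2)+k(s/2)\}$. By \eqref{eq:dual}, these regions contribute $o(1)$.

There remains the region $s\le-S$ in model (E). Write $y_\chi(s)=e^sU(s)$, where
\[
U(s)=\sqrt n\int\chi(t)\,e^{-t}\exp(-e^{s-t})\,dm(t).
\]
On the strip $|\Im t|\le\pi/2$ the integrand is analytic and bounded by $\chi(\Re t)^{1/2}e^{-\Re t}$. Its Fourier transform in $t$ is therefore at most $e^{C\ell\log\ell}e^{-\pi|\omega|/2}\le e^{C\ell\log\ell}|K(\omega)|$. Parseval's identity and \eqref{eq:y} give $|U(s)|\le e^{C\ell\log\ell}$. The same argument gives $|U'(s)|\le e^{s+C\ell\log\ell}$.

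The function $e^s/\hat f_n(s)$ is increasing, and it is at most $1/\hat f_n(0)\le C$ for $s\le0$. Hence the supremum and the total variation of $(1-\theta)y_\chi/\hat f_n$ on $(-\infty,-S]$ are at most $e^{C\ell\log\ell}$. Let $F_0$ be the distribution function of $P_0$, so that $F_0(-S)\le Ce^{-\gamma S}$. Then
\[
\sqrt n\int_{-\infty}^{-S}|u|\le\sqrt n\,\Delta\,\big(2F_0(-S)+\|u\|_1\big)^{1/2}\lesssim e^{-\gamma S/2}.
\]
Doob's inequality for the martingale $\nu((-\infty,s])/(1-F_0(s))$ gives
\[
\sqrt n\sup_{s\le-S}|\nu((-\infty,s])|=O_p(e^{-\gamma S/2}).
\]
Since $\rho=(u-\nu)/\hat f_n$, this region contributes $O_p(e^{C\ell\log\ell-\gamma S/2})=o_p(1)$. This proves \eqref{eq:locen}.

We now pass to frequencies. For $|\xi|\le\Omega+w$,
\begin{equation}\label{eq:ychi}
\F y_\chi(\xi)=\frac1{2\pi}\int_{-w}^w\F\chi(\eta)\frac{K(\xi)}{K(\xi-\eta)}\,\F y(\xi-\eta)\,d\eta+\negl,
\end{equation}
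and this is $\lesssim1$ in modulus. Indeed, the formula is exact when the integral runs over $\RR$. For $|\eta|\le\Omega$ the integrand is $\lesssim\ell e^{-\ell|\eta|/2}$, by (K1), \eqref{eq:chi} and \eqref{eq:y}. For $|\eta|>\Omega$ it is at most $C\sqrt n\,\ell e^{-\ell|\eta|}$, and $\ell\Omega=NL$.

Apply Parseval's identity to \eqref{eq:locen}. The frequencies $|\xi|\le\Omega-w$ contribute a negligible amount, by \eqref{eq:r} and \eqref{eq:ychi}. So do the frequencies $|\xi|\ge\Omega+w$, because $|\F y_\chi|\le2\sqrt n|K|$. Since $y_\chi$ and $r$ are real, we obtain
\begin{equation}\label{eq:B}
\Re\,\mathcal B(y,r)\le o_p(1),
\end{equation}
where
\[
\mathcal B(y,r)=\frac1{4\pi^2}\iint_{|\eta|\le w,\ |\omega+\eta-\Omega|\le w}\F\chi(\eta)\frac{K(\omega+\eta)}{K(\omega)}\,\F y(\omega)\,\overline{\F r(\omega+\eta)}\,d\eta\,d\omega .
\]

\medskip\noindent\textbf{Step 4. Removing the weight $f_0$.}
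Put
\[
v=y/\bar h,\qquad\sigma=hr,\qquad\zeta=\sqrt n\,\theta\nu/\bar h .
\]
These three measures are tame. Since $|h|^2=f_0$ on the support of $\theta$, \eqref{eq:link} becomes
\begin{equation}\label{eq:sigma}
\sigma=\theta v-\zeta+\mathsf e/\bar h,
\end{equation}
and the transform of the last term is negligible on $|\omega|\le2\Omega$.

By Lemma \ref{lem:factor}(ii), multiplication by $\bar h^{\pm1}$ moves frequencies only downwards. Multiplication by $h^{\pm1}$ moves them only upwards. In both cases, shifts by more than $W/2$ carry negligible weight. Hence \eqref{eq:y} and \eqref{eq:r} imply that
\begin{equation}\label{eq:spectra}
\F v\text{ is negligible on }[\Omega+w/2,\infty),\qquad\F\sigma\text{ is negligible on }[-\Omega/2,\Omega-w].
\end{equation}
We also have $\|v\|_2\lesssim1$. In (G) this follows from \eqref{eq:y} and $1/|h|\lesssim1$. In (E) it follows from $|h|^2\ge(\hat f_n+f_0)/3$ and $\Delta^2\lesssim1/n$.

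Let $P(\omega)=\theta_0((\omega-\Omega)/(2w))$. Put $v_1=\check P*v$, $\sigma_1=\check P*\sigma$ and $\zeta_1=\check P*\zeta$, and then
\[
y_1=\bar hv_1,\qquad r_1=\sigma_1/h .
\]
By \eqref{eq:spectra}, $(1-P)\F v$ is negligible on $[\Omega-2w,\infty)$ and $(1-P)\F\sigma$ is negligible on $[-\Omega/2,\Omega+2w]$. Because of the directions in which $\bar h$ and $1/h$ move frequencies, $\F y-\F y_1$ is negligible on $[\Omega-2w,\infty)$ and $\F r-\F r_1$ is negligible on $[0,\Omega+2w]$. Therefore $\mathcal B(y,r)=\mathcal B(y_1,r_1)+\negl$.

Let $Q(\omega)=\theta_0(8(\omega-\Omega)/\Omega)$. In $\mathcal B(y_1,r_1)$ we may replace the constraint $|\omega+\eta-\Omega|\le w$ by the factor $Q(\omega)$, at a negligible cost. Indeed, if $\omega+\eta<\Omega-w$, then $\F r_1(\omega+\eta)$ is negligible. If $\omega+\eta>\Omega+w$, then either $\omega>\Omega+w/2$ and $\F y_1(\omega)$ is negligible, or $\eta>w/2$ and $\F\chi(\eta)K(\omega+\eta)/K(\omega)$ is negligible. In the notation of Lemma \ref{lem:symbol},
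\begin{equation}\label{eq:pdo}
\mathcal B(y,r)=\int\overline{r_1(s)}\;\frac1{2\pi}\int Q(\omega)\,a(s,\omega)\,\F y_1(\omega)\,e^{i\omega s}\,d\omega\,ds+\negl .
\end{equation}

\medskip\noindent\textbf{Step 5. In the critical band the residual is no larger than the noise.}
Choose $A$ in Lemma \ref{lem:symbol} so large that $L^{-A}(1+\|v\|_2^2)\to0$, and write $\|\varphi\|_*^2=\int\chi_*|\varphi|^2$. We split $a=\chi+(a-\chi)$ in \eqref{eq:pdo}.

By Lemma \ref{lem:factor}(ii), $(1-Q)\F y_1$ has negligible $L_1$ norm. The first part of \eqref{eq:pdo} is thus
\[
\int\chi\,\bar r_1y_1+\negl=\int\chi\,\bar\sigma_1v_1+\negl .
\]
The second part equals
\[
\iint\mathcal R(s,s')\,\frac{\bar h(s')}{\bar h(s)}\,\bar\sigma_1(s)\,v_1(s')\,ds\,ds',\qquad
\mathcal R(s,s')=\frac1{2\pi}\int Q(\omega)\{a(s,\omega)-\chi(s)\}e^{i\omega(s-s')}d\omega .
\]
Lemma \ref{lem:symbol}, Cauchy's estimate and \eqref{eq:gevrey} give
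\[
|\mathcal R(s,s')|\le C\epsilon_n\,\chi_*(s)\,\Omega\,e^{-c\sqrt{\Omega|s-s'|}} .
\]
The region $|s-s'|>1/B$ contributes a negligible amount, because $\sqrt{\Omega/B}\ge B^3$ and because $1/|h|$, $\|v_1\|_2$ and $\|\sigma_1\|_2$ are moderate. For $|s-s'|\le1/B$ we have $|h(s')/h(s)|\le C$ and $\chi_*(s)\le C\chi_*(s')$. By Young's inequality, the second part is at most $C\epsilon_n\|\sigma_1\|_*\|v_1\|_*+\negl$ in modulus. Now \eqref{eq:B} gives
\begin{equation}\label{eq:coercive}
\Re\int\chi_*\,\bar\sigma_1v_1\le C\epsilon_n\|\sigma_1\|_*\|v_1\|_*+L^{-A}\|\sigma_1\|_2\|v_1\|_2+o_p(1).
\end{equation}

By \eqref{eq:sigma}, $v_1-\sigma_1=\zeta_1+\check P*((1-\theta)v)$ up to a function of negligible $L_2$ norm. Since $|\check P(s)|\le Cwe^{-c\sqrt{w|s|}}$, the last convolution is negligible on $[-S/2,S/2]$, and its $L_2$ norm is at most $C\|v\|_2$. Outside this interval, $\chi_*\le2L^{-A}$. Hence
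\[
\|v_1-\sigma_1\|_*\le\|\zeta_1\|_2+o(1),\qquad\|v_1\|_2\le C\|v\|_2,\qquad\|\sigma_1\|_2\le C\|v\|_2+\|\zeta_1\|_2+o(1).
\]
Inserting these bounds in \eqref{eq:coercive} yields $\|\sigma_1\|_*^2\le C\|\zeta_1\|_2^2+O_p(1)$.

For every bounded deterministic $\varphi$,
\begin{equation}\label{eq:noise}
\EE\Big|\int\varphi\,d\zeta\Big|^2\le\int|\varphi|^2\theta^2f_0/|h|^2=\int|\varphi|^2\theta^2 .
\end{equation}
Thus $\EE\|\zeta_1\|_2^2\le\|\check P\|_2^2\|\theta\|_2^2\le CSw\le CW$, and we conclude that
\begin{equation}\label{eq:key}
\|\sigma_1\|_*=O_p(\sqrt W).
\end{equation}

\medskip\noindent\textbf{Step 6. Conclusion.}
Let $\beta(\omega)=\theta_0((\omega-\Omega)/W)$. Define $\kappa$ by $\F\kappa(\omega)=1$ for $|\omega|\le\Omega$ and $\F\kappa(\omega)=\beta(|\omega|)$ otherwise. Then
\[
\kappa=\kappa_0+2\Re\check\beta,
\]
where $\F\kappa_0$ equals $1$ on $|\omega|\le\Omega-2W$ and vanishes for $|\omega|\ge\Omega-W$. By \eqref{eq:gevrey}, any fixed derivative of $\kappa$, $\kappa_0$ or $\check\beta$ is at most $L^Ce^{-c\sqrt{W|s|}}$ in modulus. All the following statements hold uniformly on $I$, where $\theta=1$.

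The transform of $\theta y$ is negligible for $|\omega|\ge\Omega+W$, also after integration against $|\omega|^j$. Hence $\kappa^{(j)}*(\theta y)=\sqrt n\,u^{(j)}+\negl$. By \eqref{eq:dkw} and the decay of $\kappa^{(j+1)}$, we have $\sqrt n\,\kappa^{(j)}*((1-\theta)\nu)=\negl$. Convolving \eqref{eq:link} with $\kappa^{(j)}$ therefore gives
\begin{equation}\label{eq:final}
\sqrt n\,u^{(j)}-\sqrt n\,\kappa^{(j)}*\nu=\kappa^{(j)}*(f_0r)+\negl .
\end{equation}
The measure $f_0r=\bar h\sigma$ is real. By \eqref{eq:spectra} and Lemma \ref{lem:factor}(ii), its transform is negligible on $[0,\Omega-W]$, hence on $|\omega|\le\Omega-W$. So $\kappa_0^{(j)}*(f_0r)$ is negligible.

Define $\zeta_2$ by $\F\zeta_2=(1-P)\mathbf 1_{[\Omega,\Omega+3W]}\F\zeta$. On $[\Omega-2W,\Omega+3W]$ we have
\[
\F\sigma=\F\sigma_1-\F\zeta_2+\negl .
\]
Below $\Omega+2w$ this follows from \eqref{eq:spectra}. Above $\Omega+2w$ it follows from \eqref{eq:sigma}, since $\F(\theta v)$ is negligible there. Using Lemma \ref{lem:factor}(ii) once more, we get
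\[
\kappa^{(j)}*(f_0r)=2\Re\,\check\beta^{(j)}*\big(\bar h(\sigma_1-\zeta_2)\big)+\negl .
\]
Let $I'=I+[-1,1]$. As $|h|\le1$ and $\|\check\beta^{(j)}\|_2\le C\Omega^j\sqrt W$, the right side is at most
\[
C\Omega^j\sqrt W\,\|\sigma_1-\zeta_2\|_{L_2(I')}+\negl
\]
in modulus. We have $\chi\ge c$ on $I'$, and $\EE|\zeta_2(s)|^2\le CW$ for every $s$ by \eqref{eq:noise}. With \eqref{eq:key}, this shows that the right side of \eqref{eq:final} is $O_p(\Omega^jW)$.

Finally, $\F\kappa-\F D_n$ is supported in $\Omega\le|\omega|\le\Omega+2W$, and $n\EE|\F\nu(\omega)|^2\le1$. Therefore $\sqrt n\,\|(\kappa-D_n)^{(j)}*\nu\|_\infty=O_p(\Omega^jW)$. By (K1),
\begin{equation}\label{eq:bias}
\|D_n^{(j)}*f_0-f_0^{(j)}\|_\infty\le\int_{|\omega|>\Omega}|\omega|^j|K(\omega)|\,d\omega\le C\Omega^jn^{-1/2}.
\end{equation}
Together with \eqref{eq:final}, these bounds give $\sqrt n\sup_I|\hat f_n^{(j)}-\widetilde f_n^{(j)}|=O_p(\Omega^jW)$. Since $W\le L^\varepsilon$, the theorem is proved. \hfill$\Box$

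\subsection{Proofs of Theorems \ref{thm:cm}, \ref{thm:gauss} and \ref{thm:eff}}

\noindent\textbf{Proof of Theorems \ref{thm:cm} and \ref{thm:gauss}.}
Write $D_n(s)=\Omega D(\Omega s)$ with $D(s)=\sin s/(\pi s)$. By Plancherel's theorem, $\|D^{(j)}\|_2^2=1/((2j+1)\pi)$. The variables $D_n^{(j)}(s-Z_i)$ are bounded by $\Omega^{j+1}$, and their mean is bounded by \eqref{eq:bias}. All mixtures are bounded and Lipschitz with common constants. By dominated convergence, the variance of these variables is
\[
\Omega^{2j+1}\Big(\frac{f_0(s)}{(2j+1)\pi}+o(1)\Big).
\]
Their covariances at distinct points are $o(\Omega^{2j+1})$, because $D^{(j)}\in L_2$. Lindeberg's theorem, \eqref{eq:bias} and Theorem \ref{thm:main} with $\varepsilon<1/4$ give
\begin{equation}\label{eq:clt}
\sqrt{\frac{(2j+1)\pi n}{\Omega^{2j+1}f_0(s)}}\,\big(\hat f_n^{(j)}(s)-f_0^{(j)}(s)\big)\to_d\mathcal N(0,1),
\end{equation}
jointly at distinct points and with independent limits. This also holds when $G_0$ depends on $n$ as in Theorem \ref{thm:main}.

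In (E), the hypothesis of Theorem \ref{thm:cm} is (A), after decreasing $\gamma$ if necessary. The difference $\hat p_n^{(j)}(x)-p_0^{(j)}(x)$ equals $x^{-j-1}u^{(j)}(\log x)$ plus a fixed linear combination of lower derivatives of $u$ at $\log x$. By \eqref{eq:clt}, the latter are of smaller order. Since $f_0(\log x)=xp_0(x)$ and $\Omega\sim L/\pi$, Theorem \ref{thm:cm} follows.

In (G) we have $\Omega=\sqrt L$ and
\[
\hat{\mathsf t}_n-\mathsf t_0=\frac{u'}{\hat f_n}-\frac{f_0'\,u}{f_0\hat f_n}.
\]
The second term is of smaller order than the first, and Theorem \ref{thm:gauss} follows from \eqref{eq:clt}. \hfill$\Box$

\medskip\noindent\textbf{Proof of Theorem \ref{thm:eff}.}
The members of $\mathcal G_\eta$ satisfy (A) with common constants, and $|f_G(s)/f_0(s)-1|\le\eta$ for each of them. Applying \eqref{eq:clt} along an arbitrary sequence in $\mathcal G_\eta$ proves the second assertion.

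For the lower bound, let $\varphi=\Theta\,\kappa_0(\cdot-s)$, with $\kappa_0$ as in Step 6. By Lemma \ref{lem:deconv}, $\varphi=k*\psi$ with
\[
\psi=\frac1{2\pi}\Re\int\F\kappa_0(\omega)\,e^{-i\omega s}\,\psi_\omega\,d\omega .
\]
Since $\F\kappa_0$ is supported in $|\omega|\le\Omega-W$, the function $\psi/(\sqrt n\,g)$ is negligible on $\RR$. Also $|\int\psi|=|\int\varphi|\le\int|\F\Theta|\le C$. For fixed $\tau\in\RR$, define
\[
dG_{n,\tau}=dG_0+\frac\tau{\sqrt{n\Omega}}\Big(\psi\,dt-\big({\textstyle\int\psi}\big)\,dG_0\Big).
\]
This measure belongs to $\mathcal G_\eta$ for large $n$. Its mixture density is $f_0(1+\tau\xi_n/\sqrt n)$, where
\[
\xi_n=\Omega^{-1/2}\Big(\varphi/f_0-{\textstyle\int\varphi}\Big),\qquad P_0\xi_n=0,\qquad\|\xi_n\|_\infty=o(\sqrt n).
\]
Lemma \ref{lem:deconv} with $\omega=0$ shows that $\Theta/f_0$ is moderate on $\RR$. The kernel $\kappa_0$ is negligible outside $[-1/B,1/B]$, and $\|\kappa_0\|_2^2\sim\kappa_0(0)\sim\Omega/\pi$. Hence $P_0\xi_n^2\to\mathcal I:=1/(\pi f_0(s))$.

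A Taylor expansion of the log-likelihood ratio and Lindeberg's theorem show that the family $(G_{n,\tau})_\tau$ is locally asymptotically normal with information $\mathcal I$. Moreover,
\[
\sqrt{n/\Omega}\,\big(f_{G_{n,\tau}}(s)-f_0(s)\big)\to\tau/\pi .
\]
In this situation the H\'ajek--Le Cam theorem \cite[Theorem 3.11.5]{vdVW} bounds the limiting maximal risk from below by the integral of $l$ under the centered normal law with variance $1/(\pi^2\mathcal I)$. This variance equals $f_0(s)/\pi$, which proves the first assertion. \hfill$\Box$

\end{document}
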